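\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Nonlinear vortex symmetrization in Gevrey spaces}
\author{Claude}
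\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear asymptotic stability, for the 2d Euler equation in the plane, of smooth, compactly supported, spectrally stable vortices with monotone angular velocity. The perturbations are small in a Gevrey space and compactly supported. They need have no symmetry, and they may displace and deform the core of the vortex. The velocity converges to a circular flow at the rates of the linear theory, and the non-radial vorticity is depleted at the center.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main equations}
Consider the incompressible Euler equation in the plane,
\begin{equation}\label{Euler}
\p_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_{\rm in},
\end{equation}
where $\nabla^\perp=(-\p_2,\p_1)$. In polar coordinates $(r,\theta)$, every radial vorticity $\omega_*(r)$ is a steady state, with velocity $r\Omega_*(r)e_\theta$ and angular velocity
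\begin{equation}\label{Omega}
\Omega_*(r)=\int_0^1s\,\omega_*(sr)\,ds.
\end{equation}
The vortex symmetrization problem asks whether a solution of \eqref{Euler} which starts near $\omega_*$ becomes circular as $t\to\infty$. We answer this question for a general class of smooth vortices.

\subsection{The linear vortex symmetrization}
Deformed vortices are seen to wind up into spirals and regain a circular shape in simulations, asymptotic expansions and experiments \cite{MMZ,BG,Sch}. Conserved quantities give Lyapunov stability of monotone vortices \cite{CL,GS}, but they do not describe this relaxation.

For the linearized equation around a strictly decreasing vortex, Bedrossian, Coti Zelati and Vicol \cite{BCV} proved that the non-circular part of the velocity decays like $t^{-1}$, and its radial component like $t^{-2}$. They also proved \emph{vorticity depletion}: the non-radial vorticity is expelled from the center, where mixing is weakest. This effect was discovered for shear flows by Bouchet and Morita \cite{BoMo}. Ionescu and Jia \cite{IJv} obtained the linear theory of vortices in Gevrey spaces, see also \cite{JiaR}. Recent linear results on depletion near other steady states include \cite{BCJ,DJ}.

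\subsection{Nonlinear inviscid damping and the vortex core}
Nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM} near the Couette flow, and by Ionescu and Jia \cite{IJa} and Masmoudi and Zhao \cite{MZ} near monotone shear flows. He, Iyer and Zhao \cite{HIZ} recently allowed perturbations of the Couette flow that reach the walls of a channel. These results use Gevrey regularity to control echoes, see \cite{DM}. For vortices, Ionescu and Jia \cite{IJp} treated a point vortex, with perturbations supported away from it.

In all these works the background shear is non-degenerate on the support of the perturbation. At the center of a smooth vortex the shear vanishes. As explained in \cite{IJv}, the linearized vorticity then has two profiles, one carried by the flow and one emitted by the core, and no change of coordinates makes both of them smooth. The nonlinear problem was left open there. To our knowledge, the literature contains no nonlinear asymptotic stability theorem for a smooth vortex.

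\subsection{The main result}
Fix $\sigma\in(1,1+1/500]$. We make two assumptions on the vortex.

\smallskip
(1) The function $\omega_*$ is radial and compactly supported, $\|\p^\nu\omega_*\|_{L^\infty(\R^2)}\le C^{|\nu|+1}|\nu|!^{\sigma}$ for all multi-indices $\nu$, and
\begin{equation}\label{mono}
\Omega_*'(r)<0\quad\text{for all }r>0,\qquad \Omega_*''(0)<0.
\end{equation}

(2) For integers $k\ge2$ and $\Im c\ge0$, $c\ne\Omega_*(0)$, the Rayleigh equation in the variable $y=\log r$,
\begin{equation}\label{Sp}
-\p_y^2\phi+k^2\phi+\frac{\p_y\omega_*}{\Omega_*-c-i0}\,\phi=0,
\end{equation}
has no nonzero solution in $H^1(\R)$.

\smallskip
Note that \eqref{mono} implies $\int\omega_*\,dx>0$. We write $f_\circ$ for the angular mean of $f$, and $f_{\ne}=f-f_\circ$.

\begin{theorem}\label{thm}
Assume (1) and (2), and let $\lambda_{\rm in},R_{\rm in}>0$. There is $\epsilon_0>0$ such that the following holds. Suppose that ${\rm supp}\,\omega_{\rm in}\subseteq\{|x|\le R_{\rm in}\}$ and
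\begin{equation}\label{data}
\sup_\nu\frac{\lambda_{\rm in}^{|\nu|}}{|\nu|!^\sigma}\|\p^\nu(\omega_{\rm in}-\omega_*)\|_{L^\infty}\le\epsilon\le\epsilon_0.
\end{equation}
Take polar coordinates centered at $x_0=\int x\,\omega_{\rm in}/\int\omega_{\rm in}$. Then there is a radial function $\omega_\infty$, with angular velocity $\Omega_\infty$ and $\sup_r|\omega_\infty(r)-\omega_*(r)|\lesssim\epsilon$, such that the solution of \eqref{Euler} has the following properties for $t\ge0$.

(i) The velocity is damped:
\begin{equation}\label{T1}
\|u(t)-r\Omega_\infty e_\theta\|_{L^2(\R^2)}\lesssim\frac{\epsilon}{\langle t\rangle},\qquad \|u(t)\cdot e_r\|_{L^2(\R^2)}\lesssim\frac{\epsilon}{\langle t\rangle^2}.
\end{equation}
In particular $\omega(t)\rightharpoonup\omega_\infty$ weakly in $L^2$.

(ii) The vorticity remains supported in a fixed ball, and there is $f_\infty\in L^2$ with
\begin{equation}\label{T2}
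\|\omega(t,r,\theta+t\Omega_\infty(r))-f_\infty(r,\theta)\|_{L^2(\R^2)}\lesssim\epsilon\langle t\rangle^{-1/20}.
\end{equation}

(iii) The non-radial vorticity is depleted:
\begin{equation}\label{T3}
\big\|(r+\langle t\rangle^{-1/2})^{-3}\omega_{\ne}(t)\big\|_{L^2(\R^2)}+\big\|r^{-3}(f_\infty-\omega_\infty)\big\|_{L^2(\R^2)}\lesssim\epsilon.
\end{equation}
\end{theorem}

\begin{remark}\label{examples}
Suppose that $\omega_*'<0$ on $(0,R_*)$ and $\omega_*=0$ beyond $R_*$. By Lemma \ref{Ray}, condition (2) then only excludes Kelvin waves, with real $c\le\Omega_*(R_*)$. It therefore holds if $r|\omega_*'|<4(\Omega_*-\Omega_*(R_*))$ on $(0,R_*)$.

An example is the Gaussian vortex truncated far out. Let $\omega_*'=-4re^{-r^2}\chi_0(r/R_*)$ with $R_*$ large, where $0\le\chi_0\le1$ is a Gevrey function equal to $1$ on $[0,1/2]$ and positive exactly on $[0,1)$. For $r\le R_*/4$ we have $\Omega_*(r)-\Omega_*(R_*)\ge\frac23(1-e^{-r^2})/r^2$, and $6r^4/(e^{r^2}-1)<4$. For $R_*/4\le r<R_*$ we have $|\Omega_*'|\gtrsim R_*^{-3}$, while $r|\omega_*'|/(R_*-r)$ is exponentially small.

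The vorticity in Theorem \ref{thm} need not be monotone or of one sign. The proof of Lemma \ref{LAP} shows that (2) persists under $C^{30}$-small radial changes of $\omega_*$ in a fixed ball.
\end{remark}

\begin{remark}
The rates \eqref{T1} are those of the linearized equation \cite{BCV}. The bound \eqref{T3} fails for a passive scalar whose modes $\pm1,\pm2$ vanish only to the generic order at the center. We do not claim that the range of $\sigma$ or the rate in \eqref{T2} is optimal. Vortices with unbounded support, including the untruncated Gaussian, are not covered.
\end{remark}

\subsection{Main ideas of the proof}
Our starting point is the key idea of Jia \cite{Jia}. The generalized eigenfunctions of a monotone shear flow are singular where the velocity $v$ equals the spectral parameter $c$, but they are Gevrey smooth when $v$ and $c$ are shifted together. One proves this by applying the limiting absorption principle to the shifted derivatives and absorbing the commutators. In \cite{IJv} the shift was carried out for linearized vortices in the variable $\log r$.

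We use the frame that rotates with the core, let $v$ be the angular velocity in this frame, and shift $\log v$ and $\log c$ together. In the time variable this shift is generated by
\[
S=t\p_t-v\p_v.
\]
The field $S$ is the same for every angular mode and obeys the Leibniz rule. Both linear profiles are smooth with respect to it. We therefore measure Gevrey regularity with $S$ and $\p_\theta$, and never introduce a profile. The argument of \cite{Jia} becomes Proposition \ref{lin1}. Four further ingredients are needed.

\emph{Echoes.} We estimate the vorticity in $L^2$ and in $H^{-2}$, and ask the second norm to decay only like $t^{-7/4}$. In this norm the nonlinearity gains a power of $t$ at the cost of one vector field (Lemma \ref{tame}). The Orr amplification is paid for by a slowly decreasing Gevrey radius (Proposition \ref{lin2}).

\emph{The motion of the core.} Without symmetry the fluid crosses the origin, where $v\p_v$ and $\p_\theta$ vanish, and the linearized operator has the translation eigenvalue. We add Cartesian fields supported in a ball of radius slightly below $t^{-1/2}$. We move the eigenvalue to the stable half plane by a boundary condition that the true solution satisfies automatically.

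\emph{Depletion.} We write the linear solution as $\cL^2g$, where $\cL$ is essentially the generator of the linear flow, and trade $t\cL$ for $S$ (Proposition \ref{lin3}).

\emph{The final vortex.} We work on intervals $[T,T^{1+b}]$ and reset the background on each. The loss in one interval is $T^{O(b^2)}$, so the accumulated loss is $T^{O(b)}$. The nonlinear gain beats it.

Several tools come from earlier work. The field $\Gamma$ below is of the type used by Wei, Zhang and Zhu \cite{WZZ}; see \cite{GNRS} for a related commutator method. Gevrey norms built from vector fields appear in \cite{BHIW}. The treatment of the long range potential in Lemma \ref{LAP} follows \cite{IJv}, and the passage from resolvent bounds to local decay is due to Kato \cite{Kato}. The explicit solution for the mode $k=1$ is classical, see \cite{BCV,IJv}.

\subsection{Organization and notations}
\begin{itemize}
\item Section \ref{setup} defines the vector fields and the norms.
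\item Section \ref{lim} proves elliptic bounds and the limiting absorption principle.
\item Section \ref{gev} proves Gevrey bounds for the linearized flow.
\item Section \ref{non} estimates the nonlinearity.
\item Section \ref{main} proves Theorem \ref{thm}.
\item The appendix contains the calculus of our Gevrey norms.
\end{itemize}
Constants in $\lesssim$ may depend on $\omega_*,\sigma,\lambda_{\rm in},R_{\rm in}$. A constant $C$ in an exponent is always absolute. The ball $\{|x|<r\}$ is denoted $B_r$, and $\{f,g\}=\nabla^\perp f\cdot\nabla g$.

\section{Vector fields and function spaces}\label{setup}

\subsection{The perturbation equation}
The solution of \eqref{Euler} is global and smooth, and it conserves $\int\omega$ and $\int x\omega$. We translate so that $x_0=0$. Since $|x_0|\lesssim\epsilon$, \eqref{data} persists with $\lambda_{\rm in}/2$ and $C\epsilon$. We apply the symmetry $\omega\mapsto-\omega(t,x_1,-x_2)$, so that from now on $\Omega_*'>0$.

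A \emph{background} is a smooth radial function $\omega_{\rm b}$ with $\int\omega_{\rm b}=\int\omega_{\rm in}$. If $\Omega_{\rm b}$ is its angular velocity, we set
\begin{equation}\label{vbeta}
v=\Omega_{\rm b}-\Omega_{\rm b}(0)=r^2V,\qquad \beta=\omega_{\rm b}'/r,\qquad\text{so that}\quad r^2\beta=\p_y^2v+2\p_yv.
\end{equation}
Define $v_*,V_*,\beta_*$ in the same way from $\omega_*$. From \eqref{Omega} we get
\begin{equation}\label{Vform}
V(x)=\int_0^1\!\!\int_0^1s_1^3s_2\log(1/s_2)\,(\Delta\omega_{\rm b})(s_1s_2x)\,ds_1ds_2,
\end{equation}
so $V_*$ is a Gevrey function of $x$. After rescaling space and time we may assume that $V_*(0)=1$ and $|V_*-1|+|\beta_*-8|\le1/10$ on $B_2$.

Fix $R\ge2$ such that $B_R$ contains the supports of $\omega_*$ and of $\omega(t)$ for $t\le1$. Let $\DD=B_{R+4}$ and $y_*=\log(R+4)$. All backgrounds, and the solution on the time intervals considered, will be supported in $B_{R+1/2}$.

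In the frame rotating with angular velocity $\Omega_{\rm b}(0)$, the function $w=\omega-\omega_{\rm b}$ solves
\begin{equation}\label{eq}
tDw-t\beta\p_\theta\psi=\cN:=-t\{\psi,w\},\qquad \Delta\psi=w,\qquad D:=\p_t+v\p_\theta.
\end{equation}

Let $\cS$ be the class of smooth functions on $\overline\DD$ which are harmonic for $r\ge R+3$ and whose angular Fourier coefficients satisfy
\begin{equation}\label{BC}
\p_y\phi_k+\varkappa_k\phi_k=0\ \text{ at }y=y_*,\qquad \varkappa_k=|k|\ \text{ if }|k|\ne1,\qquad \varkappa_{\pm1}=\pm i.
\end{equation}
Let $\cS_0$ consist of those $\phi\in\cS$ with ${\rm supp}\,\phi_\circ\subseteq\overline B_\ell$, where $\ell$ is the scale introduced below. Since $\int w=0$ and $\int xw=0$, the mode $\psi_0$ is constant and the modes $\psi_{\pm1}$ vanish for $r\ge R+1$. Hence $\psi\in\cS$.

\subsection{Vector fields}
Fix radial cutoffs of Gevrey order $\sigma$: $\chi$ equals $1$ on $B_{1/2}$ and is supported in $B_1$, and $\zeta$ equals $1$ on $B_{R+2}$ and is supported in $B_{R+3}$. For $\ell\in(0,1]$ put
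\[
\rho=(r^2+\ell^2)^{1/2},\quad \tau=\rho^2/\ell^2,\quad \chi_\ell=\chi(\cdot/\ell),\quad \tilde v=v+\ell^2,\quad q=\frac{v}{r\p_rv},\quad E=\zeta q\,r\p_r.
\]
The family $\cZ=\cZ(\omega_{\rm b},\ell)$ consists of
\begin{equation}\label{fields}
S=t\p_t-E,\qquad \p_\theta,\qquad Y=\zeta\tau^{-1}r\p_r,\qquad Y_e=\ell\chi_\ell\,e\cdot\nabla\quad(|e|=1).
\end{equation}
These fields preserve $\cS$ and $\cS_0$. We write $Y_1,Y_2$ when $e$ is a coordinate vector, and we set
\begin{equation}\label{Gamma}
\Gamma=E+t\tilde v\p_\theta=tD-S+t\ell^2\p_\theta.
\end{equation}
We always have $t\ell^2\le1$. For a word $I$ in the letters of $\cZ$, let $Z^I$ be the corresponding product. For any operator $\cP$,
\begin{equation}\label{Leib}
Z^I\cP=\sum_{J\subseteq I}(\ad^J\cP)\,Z^{I\setminus J},
\end{equation}
where $J$ runs over the subwords of $I$ and $\ad^J$ is the iterated commutator.

\subsection{Weighted spaces}
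For $m\ge0$ let $H^{m,\alpha}$ have the norm
\[
|f|_{m,\alpha}^2=\sum_{i\le m}\int_\DD|\rho^{i-\alpha}\nabla^if|^2\,\rho^{-2}dx.
\]
Let $H^{-m,\alpha}$ be the dual of $H^{m,-\alpha}$ with respect to $\rho^{-2}dx$. Thus $\alpha$ measures the size $\rho^\alpha$. For $\alpha\le\alpha'$ we have $|f|_{m,\alpha}\lesssim|f|_{m,\alpha'}\lesssim\ell^{\alpha-\alpha'}|f|_{m,\alpha}$. Fix $a=9/4$, and for $p\in\{7/4,2\}$ define
\begin{equation}\label{XY}
|f|_W=|f|_{0,a},\qquad |f|_{X_p}=|f|_{W}+\ell^{-2p}|f|_{-2,a-2p},\qquad |\phi|_{\cY_p}=\sum_{i=0}^2\ell^{-ip}|\phi|_{2-i,a+2-ip}.
\end{equation}
We abbreviate $X=X_{7/4}$ and $\cY=\cY_{7/4}$. Rescaling $B_\ell$ and the dyadic annuli to unit size gives
\begin{equation}\label{Sob}
|f|^2_{1,(\alpha+\alpha')/2}\lesssim|f|_{0,\alpha}|f|_{2,\alpha'},\qquad \sup_{B_{R+1}}\rho^{-\alpha}\tau^{-1/2}|f|\lesssim\sup_{|I|\le2}|Z^If|_{0,\alpha}.
\end{equation}
On an annulus, the second bound is the one dimensional Sobolev inequality in $y$ and in $\theta$, with $\p_y=\tau Y$.

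\subsection{Gevrey norms}
Let $t$ range over $\mathcal J=[T/2,t_*]$. A \emph{Gevrey norm} over a space $\cB$ is an expression
\begin{equation}\label{Gnorm}
\|f\|_{\cG\cB}=\sum_{n\le N}\frac1{n!^\sigma}\sup_{|I|=n}\big\|\mu_n(t)\,|Z^If(t)|_{\cB}\big\|_t,\qquad \mu_n=(n+1)^s\lambda^n(2t/T)^{-\gamma(n+1)}.
\end{equation}
Here $|s|\le3$, $\gamma\ge0$, and $\|\cdot\|_t$ is the norm of $L^\infty$, $L^2(dt/t)$ or $L^2(dt)$ on $\mathcal J$. We call $\lambda$ the radius and $N$ the order. All estimates are uniform in $N$. We take $N$ finite whenever a term is absorbed, so that the absorbed term is finite.

When $s=\gamma=0$ and the time norm is $L^\infty$, we write $\|f\|_{\lambda,N;\cB}$, and omit $N$ if $N=\infty$. Over the spaces of the previous subsection these norms are rotation invariant. Hence the angular mean, and $\p_\theta^{-1}$ on nonzero modes, are bounded. Note also that
\begin{equation}\label{mu}
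\mu_n\le(m+1)^3\lambda^m\mu_{n-m}.
\end{equation}

The radii will be at most $\lambda_0$, a small constant. We always assume that
\begin{equation}\label{adm}
\mathfrak b(\omega_{\rm b},\ell,\lambda):=\sum_{|\nu|\le30}\|\p^\nu(V-V_*)\|_{\lambda;\rho^{-|\nu|}L^\infty(\DD)}\le\epsilon_*,
\end{equation}
where $\epsilon_*$ is a small constant. Then $v\approx r\p_rv\approx r^2$ on $\DD$.

A \emph{symbol} is a function whose derivatives of order $n$ in $t\p_t,\rho\p_1,\rho\p_2$ are bounded by $C^{n+1}n!^\sigma$, uniformly in $\ell$. Examples are $x/\rho$, $\ell/\rho$, $t\ell^2$, $T/t$, $\chi_d$ for $d\gtrsim\ell$, and fixed Gevrey functions. A function $c$ is \emph{admissible} if $\|(t\p_t)^i\p^\nu c\|_{\lambda;\rho^{-|\nu|}L^\infty}\lesssim1$ for $i+|\nu|\le10$. An admissible operator of order $m\le2$ and degree $d$ is
\[
\cP=\sum_{|\nu|\le m}c_\nu\,\rho^{d+|\nu|}\p^\nu,\qquad c_\nu\text{ admissible}.
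\]
For an operator of this form, let $|\cP|$ be the supremum of $\rho^i|\nabla^ic_\nu|$ over $i\le2$. It controls the norm of $\cP:H^{m'+m,\alpha}\to H^{m',\alpha+d}$ for indices between $-2$ and $2$. Negative norms are used only for functions supported in $\overline B_{R+3}$.

\begin{lemma}\label{calc}
If $\lambda_0,\epsilon_*$ are small, the following hold with constants independent of $\lambda$ and $\ell$.

(i) Symbols, and the functions $q^{\pm1}$, $\beta$, $(\tilde v/\rho^2)^{\pm1}$ with their first ten $\rho\nabla$ derivatives, are admissible.

(ii) If $\cP$ is admissible, then $\ad^J\cP$ has the same order and degree, and
\begin{equation}\label{adP}
\sum_{n\ge1}(n+1)^4\frac{\lambda^n}{n!^\sigma}\sup_{|J|=n}|\ad^J\cP|\lesssim\lambda.
\end{equation}
The same holds for $t^{-1}\ad^J(t\cP)$.

(iii) On $B_{R+2}$ let $\cM$ be the set of admissible combinations of $\p_\theta,Y,Y_1,Y_2$. It contains $\tau^{-1}\rho\p_i$, and the commutators of $Z\in\cZ$ with $\Gamma,\p_\theta,Y,Y_1,Y_2$. For $J\neq\emptyset$, $\ad^J(tD)$ is $t\ell^2$ times a combination of $\p_\theta,Y,Y_1,Y_2$ whose coefficients satisfy \eqref{adP} in $L^\infty$.
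\end{lemma}

The proof is in the appendix. By \eqref{Leib}, \eqref{mu} and \eqref{adP}, admissible operators are bounded in Gevrey norms. Moreover, we have the following \emph{transfer principle}. If $|f|_{\cB}\lesssim|\cP f|_{\cB'}$ on a class preserved by $\cZ$, and $|\ad^J\cP|$ controls the norm of $\ad^J\cP:\cB\to\cB'$, then
\begin{equation}\label{transfer}
\|f\|_{\cG\cB}\lesssim\|\cP f\|_{\cG\cB'}.
\end{equation}
Indeed, apply the inequality to $Z^If$. The commutators contribute $O(\lambda)\|f\|_{\cG\cB}$, which is absorbed.

For commutators with vector fields we use that $\binom nm\ge n-m+1$ for $1\le m\le n$. With $n'=n-m+1$ this gives
\begin{equation}\label{comb}
\binom nm\frac{\mu_n}{n!^\sigma}\le m^3\,\frac{\lambda^{m-1}}{m!^\sigma}\cdot\frac{n'\mu_{n'}}{n'!^\sigma}.
\end{equation}
If $m\le n/2$, then $\binom nm\ge n'2^{m-1}/m$, and the right side may be multiplied by $(m2^{1-m})^{\sigma-1}$.

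\section{The limiting absorption principle}\label{lim}

In this section we only use the terms of \eqref{adm} with no vector fields. The constants are independent of $\ell$ and $\lambda_0$.

\subsection{Elliptic bounds}
For $d>0$ let $\varrho=\p_yv/(v+d)>0$. By \eqref{vbeta}, $r^2\beta/(v+d)=\varrho'+\varrho^2+2\varrho$. Hence
\begin{equation}\label{pos}
\int_{-\infty}^{y_*}|\phi'|^2+\frac{r^2\beta}{v+d}|\phi|^2\,dy=\int_{-\infty}^{y_*}|\phi'-\varrho\phi|^2+2\varrho|\phi|^2\,dy+\varrho|\phi|^2(y_*)\ge0.
\end{equation}
Define $A=\Delta-\beta/\tilde v$.

\begin{lemma}\label{ell}
Let $\phi\in\cS$ and $m\in\{0,1,2\}$. Then
\begin{align}
|\phi|_{m,\alpha}&\lesssim|A\phi|_{m-2,\alpha-2},&&|\alpha|\le9/4,\label{e1}\\
|\phi|_{m,\alpha}&\lesssim|\Delta\phi|_{m-2,\alpha-2},&&|\alpha|\le3/4,\ \phi\in\cS_0.\label{e2}
\end{align}
For $p\in\{7/4,2\}$,
\begin{equation}\label{e3}
|\tilde v\phi|_{\cY_p}\lesssim|\tilde vA\phi|_{X_p},\qquad \inf_{c\in\mathbb C}|\phi-c|_{\cY_p}\lesssim|\Delta\phi|_{X_p},
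\end{equation}
and one may take $c=0$ if $\phi\in\cS_0$. All these bounds also hold in Gevrey norms. For smooth $f$ supported in $\overline B_{R+3}$, there is a unique $A^{-1}f\in\cS$, and a unique $\Delta^{-1}f_{\ne}\in\cS$ with zero angular mean.
\end{lemma}

\begin{proof}
Test $-A\phi$ with $\rho^{-2\alpha}\bar\phi$ and put $\varphi=\rho^{-\alpha}\phi$. Since $\Re\varkappa_k\ge0$, the real part is at least
\[
\int_\DD|\nabla\varphi|^2+\big(\beta/\tilde v-\alpha^2r^2\rho^{-4}\big)|\varphi|^2\,dx.
\]
For $\alpha=0$ this dominates $|\phi|_{1,0}^2$, by \eqref{pos} with $d=\ell^2$ and the bound $|\beta/\tilde v|\lesssim\rho^{-2}$. This gives solvability. For $0<\alpha\le9/4$ we have $\beta/\tilde v\ge6\rho^{-2}$ on $B_2$ and $\alpha^2<6$. The error from $r\ge2$ is controlled by the case $\alpha=0$. This proves \eqref{e1} for $m=1$ and $\alpha\ge0$.

The argument applies to weak solutions with arbitrary right sides, and to the adjoint boundary condition. Duality therefore gives $\alpha<0$. The case $m=2$ follows from
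\begin{equation}\label{loc}
|\phi|_{2,\alpha}\lesssim|\Delta\phi|_{0,\alpha-2}+|\phi|_{0,\alpha},
\end{equation}
valid for every $\alpha$. This is interior regularity on dyadic regions, together with the explicit form of the modes of $\phi$ for $r\ge R+3$. The case $m=0$ follows by duality from the interior $H^2$ bound for the adjoint problem.

On nonzero modes, \eqref{e2} is proved in the same way, since $k^2/r^2\ge\rho^{-2}$ and $\alpha^2<1$. For the radial part, which is supported in $\overline B_\ell$, it is the rescaled estimate for compactly supported functions.

The first bound in \eqref{e3} follows from \eqref{e1} and \eqref{Sob}. For the second, by \eqref{Sob} and \eqref{loc} it suffices to show that $\inf_c|\phi-c|_{0,\alpha}\lesssim|\Delta\phi|_{-2,\alpha-2}$ for $\alpha=a+2-2p\in\{1/4,3/4\}$. Only radial $\phi$ remain to be considered. Given a radial $h$ with $\int_\DD h=0$, define $\varphi$ by
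\[
r\p_r\varphi=\int_0^rh\,s\,ds=-\int_r^{R+4}h\,s\,ds,\qquad\varphi(R+4)=0.
\]
Use the first formula for $r\le\ell$ and the second for $r\ge\ell$. As $\alpha>0$, Hardy's inequality gives $|\varphi|_{2,-\alpha}\lesssim|h|_{0,-\alpha-2}$. The claim follows from $\int\phi h=\int\varphi\Delta\phi$.

The Gevrey versions follow from \eqref{transfer}. This applies modulo constants as well, because $\ad^J\Delta$ annihilates constants.
\end{proof}

\subsection{The Rayleigh equation}
In this subsection primes denote $\p_y$, and $\Sigma=v''+2v'$.

\begin{lemma}\label{Ray}
Let $v=v_*$ or $v=e^{2y}$, and $c\ne0$. Suppose that $\phi\in H^1_{\rm loc}$ is nonzero, decays at $-\infty$, and solves
\begin{equation}\label{Ray1}
-\phi''+k^2\phi+\frac{\Sigma}{v-c}\phi=0,
\end{equation}
where for real $c$ the quotient is one of its two boundary values.

(i) If $|k|=1$, then $\phi$ is a multiple of $h=e^y(c-v)$.

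(ii) If $|k|\ge2$, $\Sigma\ge0$ and $\phi\in H^1(\R)$, then $c>0$, and $\Sigma$ vanishes at any point where $v=c$.
\end{lemma}

\begin{proof}
Suppose that $v(y_c)=c$ and $\phi(y_c)=0$. Then $\phi/(v-c)\in L^2_{\rm loc}$ by Hardy's inequality, so $\phi\in C^1$. If moreover $\phi=0$ to the left of $y_c$, Gronwall's inequality for $\sup_{[y_c,y]}|\phi'|$ gives $\phi\equiv0$. Thus a solution which vanishes near $-\infty$ is zero. Since $h$ solves \eqref{Ray1} for $|k|=1$, and the decaying solution near $-\infty$ is unique up to a factor, (i) follows.

For (ii), multiply by $\bar\phi$ and integrate. The real part excludes $c<0$. The imaginary part excludes $c\notin\R$, as $\Sigma>0$ near $-\infty$. If $v(y_c)=c$ and $\Sigma(y_c)>0$, it gives $\phi(y_c)=0$. Then $h>0$ on $(-\infty,y_c)$, and integration by parts yields
\[
\int_{-\infty}^{y_c}h^2|(\phi/h)'|^2+(k^2-1)|\phi|^2\,dy=0.
\]
So $\phi\equiv0$, a contradiction.
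\end{proof}

Let $\varpi>0$ be a weight on $(-\infty,y_*]$ with $|\varpi'|\le\frac34\varpi$, and let $k\ne0$. Define $\|\phi\|_{\cH}^2=\int\varpi^2(|\phi'|^2+k^2|\phi|^2)dy$. Let $\cH^*$ be the dual, with respect to $dy$, of the same space with weight $1/\varpi$. For $f$ supported in $r\le R+1$ and $c\notin\R$,
\begin{equation}\label{form}
\Big\|\frac{r^2f}{v-c}\Big\|_{\cH^*}\lesssim|k|^{-1}\|f\|_{\cH}.
\end{equation}
Indeed, $r^2/(v-c)$ is bounded outside a unit neighborhood of the point where $v=|c|$. In that neighborhood we use the variable $z=v/|c|$ and the bound $|\int g(z)(z-c/|c|)^{-1}dz|\lesssim\|\hat g\|_{L^1}\lesssim\|g\|_{L^2}^{1/2}\|g\|_{H^1}^{1/2}$. If $g$ is the localized product of $f$ and a test function, both of unit norm, then $\|g\|_{L^2}\lesssim|k|^{-3/2}$ and $\|g\|_{H^1}\lesssim|k|^{-1/2}$.

Let $\mathcal R_{k,c}:\cH\to\cH^*$ be the operator in \eqref{Ray1} for the given background, in weak form with the boundary condition \eqref{BC}.

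\begin{lemma}\label{LAP}
If $\epsilon_*$ is small, then $\mathcal R_{k,c}$ is invertible for $k\Im c>0$. The inverse is bounded uniformly in $k$, $c$, $\varpi$ and the background.
\end{lemma}

\begin{proof}
Split the potential as
\begin{equation}\label{split}
\frac{\Sigma}{v-c}=\frac{\Sigma}{v+|c|}+\frac{\Sigma}{v-c}\cdot\frac{|c|+c}{v+|c|}.
\end{equation}
The first term is bounded. With this term alone, the operator is uniformly coercive when tested with $\varpi^2\bar\phi$, by \eqref{pos} and $k^2-9/16\ge7k^2/16$. The second term is a compact perturbation. It therefore suffices to prove the a priori bound.

Suppose that it fails along a sequence with $\epsilon_*\to0$, $\|\phi_n\|_\cH=1$ and $\mathcal R_{k_n,c_n}\phi_n\to0$. By \eqref{form} we may assume that $k_n=k$. The $c_n$ are bounded, since the potential tends to zero as $|c|\to\infty$. We may assume that they converge.

Put $y_n=\frac12\log|c_n|$ if $c_n\to0$, and $y_n=0$ otherwise. Translate by $y_n$, divide $v,\Sigma,c_n$ by $e^{2y_n}$, and normalize $\varpi_n(0)=1$, keeping $\|\phi_n\|_\cH=1$. A subsequence of $\phi_n$ converges weakly in $H^1_{\rm loc}$ to some $\phi$ with $|\phi|\lesssim e^{3|y|/4}$.

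The second term of \eqref{split} is $O(e^{-2|y|})$ for large $|y|$. On bounded intervals its pairing with $\varpi_n^2|\phi_n|^2$ tends to zero if $\phi=0$, by the proof of \eqref{form}. Coercivity thus forces $\phi\ne0$. Writing $(v-c)^{-1}=(v')^{-1}\p_y\log(v-c)$, where the logarithms converge in $L^2_{\rm loc}$, we can pass to the limit. So $\phi$ solves \eqref{Ray1} with $c\ne0$ and $k\Im c\ge0$. The growth bound forces $\phi$ to decay at $-\infty$.

If $y_n\to-\infty$, the limit has $v=e^{2y}$ on $\R$. Solutions behave like $e^{\pm\sqrt{k^2+8}\,y}$ at $+\infty$, so $\phi\in H^1(\R)$. This contradicts Lemma \ref{Ray}, since $\Sigma>0$ and $h$ grows.

If $y_n=0$, then $v=v_*$ and \eqref{BC} holds. For $|k|\ge2$, extend $\phi$ by a multiple of $e^{-|k|y}$. This contradicts assumption (2), which is unchanged by our normalizations; for $k<0$ take complex conjugates. For $|k|=1$, the function $h$ must satisfy $h'=-ikh$ at $y_*$. This means $c=v(y_*)+v'(y_*)/(1+ik)$, so $k\Im c<0$, again a contradiction.
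\end{proof}

\subsection{Local decay}
\begin{proposition}\label{Kato}
Let $\alpha\in[-7/4,-5/4]$ and $0<t_0<t_1\le\ell^{-2}$. Let $f,F_1,F_2$ be smooth and supported in $\overline B_{R+1}$, let $\phi(t)\in\cS_0$, and suppose that
\[
Df-\beta\p_\theta\phi=F_1+\p_\theta F_2,\qquad\Delta\phi=f+F_3,\qquad f(t_0)=0.
\]
Then, with Lebesgue measure on $[t_0,t_1]$,
\[
\|f\|_{L^\infty H^{0,\alpha}}+\|\phi\|_{L^2H^{1,\alpha+1}}\lesssim\|F_1\|_{L^1H^{0,\alpha}}+\|F_2\|_{L^2H^{1,\alpha+1}}+\|F_3\|_{L^2H^{-1,\alpha-1}}.
\]
\end{proposition}

\begin{proof}
It suffices to treat each angular mode uniformly. For $k=0$ we have $\p_tf=F_1$. As $\phi$ is then supported in $\overline B_\ell$, testing its equation with $\bar\phi$ gives $|\phi|_{1,\alpha+1}\lesssim\ell|f|_{0,\alpha}+|F_3|_{-1,\alpha-1}$. Now use $\ell^2t_1\le1$.

For $k\ne0$ take $\varpi=\rho^{-\alpha-1}$. The three spatial norms are equivalent to $\|\varpi rf\|_{L^2_y}$, $\|\phi\|_\cH$ and $\|r^2F_3\|_{\cH^*}$. Extend the $F_i$ by zero after $t_1$. We claim that the solution of $(\p_t+ikv)f^0=F_1+ikF_2$ with zero data satisfies
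\begin{equation}\label{free}
\|\varpi rf^0\|_{L^\infty L^2}+|k|\,\|r^2f^0\|_{L^2\cH^*}\lesssim\|\varpi rF_1\|_{L^1L^2}+\|F_2\|_{L^2\cH}.
\end{equation}
Consider the second term on the left. The contribution of $F_2$ is bounded by the Laplace transform and \eqref{form}. For $F_1$ it suffices to consider $e^{-ikvt}g$, with $g$ localized to $r\approx r_0$. Take the Fourier transform in $v/r_0^2$ and use $\int(k^2+(\xi-kr_0^2t)^2)^{-1}dt=\pi k^{-2}r_0^{-2}$. Then sum the squares over dyadic $r_0$. The first term is now bounded by the energy identity, in which $F_2$ contributes at most $C|k|\|r^2f^0\|_{L^2\cH^*}\|F_2\|_{L^2\cH}$.

The difference $f-f^0$ solves $(\p_t+ikv)(f-f^0)=ik\beta\phi$. By \eqref{e2} the solution continues past $t_1$ with at most exponential growth. Its Laplace transform at the point $-ikc$ satisfies $\mathcal R_{k,c}\hat\phi=-r^2(\hat f^0+\hat F_3)$. Lemma \ref{LAP} and the Paley--Wiener theorem bound $\|\phi\|_{L^2\cH}$. Finally apply \eqref{free} to $f$, with $F_2+\beta\phi$ in place of $F_2$.
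\end{proof}

\section{Gevrey bounds for the linearized flow}\label{gev}

In this section and the next, $b>0$ is a small absolute constant, $\ell$ is small depending on all fixed parameters, and
\begin{equation}\label{par}
\delta=\ell^{b^2},\qquad T'=\delta^4\ell^{-2},\qquad1\le T\le t_*\le T',\qquad\kappa=\sigma-1.
\end{equation}
In particular $\log(2T'/T)\le\delta^{-1}$. All radii lie in $[\lambda_\flat,\lambda_0]$, where $\lambda_\flat=2^{-\kappa/2}\lambda_0$. For $\gamma=\delta^2$ we denote the norm \eqref{Gnorm} by
\[
[f]_{s,N;\cB}\ \text{ for }L^2(dt/t),\qquad[f]^\infty_{s,N;\cB}\ \text{ for }L^\infty,\qquad[f]^*_{s,N;\cB}\ \text{ for }L^2(dt).
\]
Note that $1-\delta\le(2t/T)^{-\gamma}\le1$.

If $\cG^+$ is obtained from $\cG$ by replacing $(s,N)$ with $(s+\sigma,N+1)$, then $\|Zf\|_{\cG\cB}\lesssim\|f\|_{\cG^+\cB}$ for $Z\in\cZ$. Also, a Gevrey norm based on $L^\infty_t$ controls any Gevrey norm based on $L^\infty_t$ or $L^2(dt/t)$ at radius $(1-C\delta)\lambda$, with a factor $\delta^{-C}$. This remains true after applying a fixed number of fields, if the order is lowered by that number. We call this step \emph{reducing the radius}.

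Define
\[
P=tD-\cK,\qquad\cK f=t\beta\p_\theta\Delta^{-1}f_{\ne}.
\]
In this section $f$ and the forcing terms are smooth, are supported in $\overline B_{R+1}$, and vanish for $t\le2T/3$. We write $P^{-1}$ for the forward solution operator.

\subsection{The commutator argument}
\begin{proposition}\label{lin1}
Let $\alpha\in[-7/4,-5/4]$, $|s|\le2$, $\iota\in\{0,1,2\}$, and $(P+\iota)f=F_1+t\p_\theta F_2$. Then, at any order $N$,
\begin{equation}\label{L1}
\delta[f]_{s+\frac12;H^{0,\alpha}}+[f]^\infty_{s;H^{0,\alpha}}+[\Delta^{-1}f_{\ne}]^*_{s;H^{1,\alpha+1}}\lesssim\delta^{-1}[F_1]_{s-\frac12;H^{0,\alpha}}+[F_2]^*_{s;H^{1,\alpha+1}}.
\end{equation}
For the equation $(tD+\iota)f=F_1$, the bound on the first two terms holds for every $\alpha$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\mu=t^{-\Lambda}$ with $\Lambda>0$. In the notation of Proposition \ref{Kato}, with the same spatial norms,
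\begin{equation}\label{damped}
\begin{split}
\|\mu f\|_{L^\infty}&+\Lambda^{1/2}\|\mu f\|_{L^2(dt/t)}+\|\mu\phi\|_{L^2(dt)}\\
&\lesssim\Lambda^{-1/2}\|\mu\,tF_1\|_{L^2(dt/t)}+\|\mu F_2\|_{L^2(dt)}+\|\mu F_3\|_{L^2(dt)}.
\end{split}
\end{equation}
To see this, apply that proposition on $[T/2,t]$ for each $t$ and square it. Then either multiply by $\mu(t)^2$, or integrate against $2\Lambda\mu^2dt/t$. Use the Cauchy--Schwarz and Young inequalities in $\log t$ for $F_1$, and Fubini's theorem for the other terms.

{\bf Step 2.} Suppose that $f=f_{\ne}$, and let $\phi=\Delta^{-1}f$. For $|I|=n$ we apply \eqref{damped} to $t^\iota Z^If$ and $t^\iota Z^I\phi\in\cS_0$, with $\Lambda=\delta^2(n+1)+\iota$, and sum over $n$. There are three kinds of commutators.

The term $F_3=-[Z^I,\Delta]\phi$ contributes $O(\lambda)[\phi]^*_s$, by \eqref{adP}.

Next consider $\ad^J(t\beta\p_\theta)Z^{I\setminus J}\phi$ with $J\ne\emptyset$. If $J$ contains no $Y_e$, the operator is $t\p_\theta$ times a radial function. We put the term in $F_2$, where it contributes $O(\lambda)[\phi]^*_s$. Otherwise the operator is supported in $\overline B_\ell$, and we put the term in $F_1$. On this ball $|t\rho\nabla g|_{0,\alpha}\lesssim\delta^2t^{1/2}|g|_{1,\alpha+1}$, so the contribution is $O(\delta)[\phi]_s^*$. The term $Z^I(t\p_\theta F_2)$ is split in the same way.

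Finally, by Lemma \ref{calc}(iii) and \eqref{comb}, the term $[Z^I,tD]f$ contributes $O(\delta^{3}/\lambda)[f]_{s+1/2}$.

The constants here do not depend on $\lambda_0$. All commutators are absorbed by choosing first $\lambda_0$ and then $\ell$ small.

{\bf Step 3.} For the transport equation, use the conservation of $|f|_{0,\alpha}$ in place of Proposition \ref{Kato}. Only the last commutator occurs. This also covers the radial part of $f$.
\end{proof}

\subsection{Bounds in negative norms}
\begin{proposition}\label{lin2}
If $F$ is supported in $\overline B_{R+1/2}$, $|s|\le1$ and $f=P^{-1}F$, then
\begin{equation}\label{L2}
[f]_{s+1-3\kappa,N;X}+[f]^\infty_{s,N;X}\lesssim\delta^{-8}[F]_{s,N+3;X}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha=a-7/2=-5/4$, and normalize $[F]_{s,N+3;X}=1$.

{\bf Step 1.} We write
\begin{equation}\label{rep}
F=\sum_{i+j\le2}E^i\p_\theta^jF_{ij},\qquad[F_{ij}]_{s,N+3;H^{0,\alpha}}\lesssim\ell^{7/2}.
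\end{equation}
The piece $\chi_\ell F$ goes into $F_{00}$. The rest equals $\zeta_1(1-\chi_\ell)A\Phi$, where $\Phi=A^{-1}F$, and $\zeta_1$ is a cutoff supported in $B_{R+1}$ and equal to $1$ on $B_{R+1/2}$. This operator is a sum of terms $E^i\p_\theta^j\circ c_{ij}\rho^{-2}$ with admissible $c_{ij}$. So \eqref{rep} follows from \eqref{e1}. Since $\p_\theta$ commutes with $P$ and $E$, we treat each $j$ separately and drop it from the notation.

{\bf Step 2.} On $B_{R+2}$ we have $Ev=v$, and therefore $[E,tD]=tD-S-E$. Put $\cK_1=[E,\cK]$, $\cK_2=[E,\cK_1]$ and $\cQ=S-P-\cK+\cK_1$. Then
\[
PE=E(P+1)+\cQ,\qquad PE^2=E^2(P+2)+E(2\cQ-1)-\cQ+\cK_1-\cK_2.
\]
Consequently $P^{-1}(F_0+EF_1+E^2F_2)=f_0+Ef_1+E^2f_2$, where
\begin{align*}
(P+2)f_2&=F_2,\\
(P+1)f_1&=F_1-(2\cQ-1)f_2,\\
Pf_0&=F_0-\cQ f_1+(\cQ-\cK_1+\cK_2)f_2.
\end{align*}
We solve these equations in order with Proposition \ref{lin1}. The terms $Pf_2$ and $Pf_1$ are read off from the preceding equations. By \eqref{e2} and $[E,\Delta^{-1}]=\Delta^{-1}[\Delta,E]\Delta^{-1}$, each of $\cK g,\cK_1g,\cK_2g$ equals $t\p_\theta G$, with $G$ bounded in $H^{1,\alpha+1}$ by $\Delta^{-1}g_{\ne}$. The only loss comes from $S$, which costs $\sigma$ in the index $s$, while \eqref{L1} gains $1$. Hence
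\[
[f_i]_{s+1-2\kappa,N+1;H^{0,\alpha}}+[f_i]^\infty_{s,N+1;H^{0,\alpha}}\lesssim\delta^{-6}\ell^{7/2}.
\]
The same bounds follow for $f$ in $H^{-2,\alpha}$.

{\bf Step 3.} We have $tDf=F+\cK f$. By \eqref{e2}, also in Gevrey norms,
\[
|\cK f|_W\lesssim\ell^{-2}\ell^{-3/2}|\Delta^{-1}\p_\theta f|_{0,3/4}\lesssim\ell^{-7/2}|\p_\theta f|_{-2,\alpha}.
\]
Thus $[\cK f]_{s-3\kappa,N;W}\lesssim\delta^{-6}$. The transport case of Proposition \ref{lin1} gives the bounds in $W$.
\end{proof}

\subsection{Depletion}
The next estimate passes from a scale $d$ to the smaller scale $\ell$ without losing a power of $d/\ell$.

\begin{proposition}\label{lin3}
Let $\ell\le d\le1$, $2T\le T'=t_*$ and $\rho_d=(r^2+d^2)^{1/2}$. Assume that \eqref{adm} holds with $\rho_d^{-|\nu|}L^\infty$ in place of $\rho^{-|\nu|}L^\infty$. Let $F=F_{\ne}$ vanish for $t\ge T$ and satisfy
\begin{equation}\label{Fhyp}
\|F\|_{\lambda;\rho_d^{a+1}L^2(dx)}+\sum_{m\le3}d^{m-a}\|\nabla^mF\|_{\lambda;L^\infty(B_{d/4})}\le M.
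\end{equation}
Then $\|P^{-1}F\|_{(1-C\delta)\lambda;X}\le\delta^{-C}M$ on the interval $[T'/2,T']$.
\end{proposition}

\begin{proof}
On nonzero modes let $\cL=\p_\theta(\tilde v-\beta\Delta^{-1})$, so that $P=t\p_t+t\cL-t\ell^2\p_\theta$. The operator $\cL$ commutes with $P$. Its inverse $\cL^{-1}=\Delta A^{-1}\tilde v^{-1}\p_\theta^{-1}$ preserves support in $\overline B_{R+1}$. By \eqref{e1} it maps $H^{0,\alpha}$ to $H^{0,\alpha-2}$ for $|\alpha|\le9/4$. All bounds below are in Gevrey norms.

{\bf Step 1.} We show that $\cL^{-1}F$ is $O(M)$ in $H^{0,1/4}$. Let $F_c=\chi_{d/4}F$. On the support of $F-F_c$ we have $\rho\approx\rho_d$, so this part is $O(M)$ in $H^{0,9/4}$.

For the core part put $\phi=-\beta^{-1}\p_\theta^{-1}F_c$; recall that $\beta$ is close to $8$ on $B_2$. Then $\cL\Delta\phi=\p_\theta(\tilde v\Delta\phi)+F_c$, that is,
\[
\cL^{-1}F_c=\Delta\phi-\Delta A^{-1}\Delta\phi.
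\]
So it suffices to bound $\Delta\phi$ in $H^{0,1/4}$. Since $\Delta\phi=x^\perp\cdot\nabla\Delta\p_\theta^{-1}\phi$, it is $O(Md^{a-3})$ in $\rho L^\infty$. It is supported in $B_d$, and $d^{a-3}(\int_{B_d}\rho^{3/2}\rho^{-2}dx)^{1/2}\lesssim1$. The claim follows. Hence $\cL^{-2}F$ is $O(M)$ in $H^{0,-7/4}$.

{\bf Step 2.} Let $g=P^{-1}\cL^{-2}F$ and $g_1=\cL g$, so that $P^{-1}F=\cL g_1$. We reduce the radius a fixed number of times, and omit factors $\delta^{-C}M$. By Proposition \ref{lin1}, $g$ is bounded in $H^{0,-7/4}$. By \eqref{e2}, $g_1$ is bounded in $H^{0,1/4}$.

For $t\ge T$ both $g$ and $g_1$ solve the homogeneous equation, so on them
\[
t\cL=-S-E+t\ell^2\p_\theta.
\]
On $[T'/2,T']$ we have $t^{-1}\le2\delta^{-4}\ell^2$. Hence $g_1$ is $O(\ell^2)$ in $H^{-1,-7/4}$, and $\cL g_1$ is $O(\ell^4)$ in $H^{-2,-7/4}$. The latter is then $O(\ell^{7/2})$ in $H^{-2,-5/4}$, as required.

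By \eqref{e2}, $\Delta^{-1}g_1$ is $O(\ell^2)$ in $H^{1,1/4}$, and so it is bounded in $H^{0,9/4}$. So is $\tilde vg_1$. Therefore $\cL g_1$ is bounded in $W$.
\end{proof}

\section{Gevrey bounds for the nonlinear terms}\label{non}

Let $w$ solve \eqref{eq} on $\mathcal J$. Write $\Theta=\p_\theta\psi$ and
\[
\mathbf g=\big(\psi_{\ne},\,\Theta,\,\Gamma\psi,\,(\Gamma\psi)_{\ne},\,Y_1\psi,\,Y_2\psi\big),\qquad\mathbf w=\big(w,\,\Gamma w,\,\p_\theta w,\,Yw,\,Y_1w,\,Y_2w\big).
\]
For a large order $N$, define the low norm
\begin{equation}\label{low}
L=\|\mathbf g\|_{\lambda_\flat,N/2+5;\cY_2}+\|\mathbf w\|_{\lambda_\flat,N/2+5;W}.
\end{equation}
Let $\eta$ be a fixed nondecreasing Gevrey function of $t/T$, equal to $0$ for $t\le2T/3$ and to $1$ for $t\ge T$.

\subsection{Mixing and the null structure}
\begin{lemma}\label{mix}
For $p\in\{7/4,2\}$ and any Gevrey norm with $|s|\le1$,
\[
\|\mathbf g\|_{\cG\cY_p}+\|\mathbf w\|_{\cG W}\lesssim\|w\|_{\cG^+X_p}+\|\cN\|_{\cG X_p}.
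\]
\end{lemma}

\begin{proof}
By \eqref{e3}, $\psi$ is bounded in $\cY_p$ modulo constants. The functions $\psi_{\ne},\Theta,Y_i\psi$ belong to $\cS_0$, and $\Delta Y_i\psi=Y_iw+[\Delta,Y_i]\psi$. So \eqref{e3} bounds them too. Let $H=\cN-Sw+t\ell^2\p_\theta w$. By \eqref{eq} and \eqref{Gamma}, $\Gamma w=H+t\beta\Theta$, and $|t\beta\Theta|_W\lesssim|\Theta|_{\cY_p}$. A direct computation now gives
\[
\tilde vA(\tilde v^{-1}\Gamma\psi)=H+\tilde v[\Delta,\tilde v^{-1}E]\psi-\beta\tilde v^{-1}E\psi.
\]
The operator acting on $\psi$ on the right is admissible of order $2$ and degree $-2$, and annihilates constants. Since $\tilde v^{-1}\Gamma\psi=t\Theta+\tilde v^{-1}E\psi\in\cS$, the first bound in \eqref{e3} completes the proof.
\end{proof}

\begin{lemma}\label{tame}
For any Gevrey norm of order at most $N$,
\begin{equation}\label{N1}
\|\cN\|_{\cG X}\lesssim\ell^{1/4}L\,\big(\|\mathbf g\|_{\cG\cY}+\|\mathbf w\|_{\cG W}\big).
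\end{equation}
In particular, if $L\le\ell^{-1/8}$ and $|s|\le1$, then
\begin{equation}\label{N2}
\|\cN\|_{\cG X}\lesssim\ell^{1/4}L\,\|w\|_{\cG^+X}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $U=t\{\psi,\cdot\}$. On $B_{R+2}$,
\begin{equation}\label{U}
U=\frac{t(1-\chi_\ell)}{qr^2}\big(\Gamma\psi\,\p_\theta-\Theta\,\Gamma\big)+\frac t\ell\big(Y_1\psi\,\p_2-Y_2\psi\,\p_1\big).
\end{equation}
By Lemma \ref{calc}(iii), $U$ is a combination of $\Gamma,\p_\theta,Y,Y_1,Y_2$ with coefficients $t\rho^{-2}cg$, where $c$ is admissible and $g$ is a component of $\mathbf g$. We have $|g|_{0,3/4}\le\ell^{7/2}|g|_\cY$ and $t\rho^{-2}\tau^{1/2}\rho^{3/4}\ell^{7/2}\le\ell^{1/4}$. So \eqref{Sob} gives, for $f$ supported in $B_{R+1}$,
\begin{equation}\label{B1}
\begin{split}
\|t\rho^{-2}g\|_{L^\infty(B_{R+1})}&\lesssim\ell^{1/4}\sup_{|I|\le2}|Z^Ig|_\cY,\\
|t\rho^{-2}gf|_W&\lesssim\ell^{1/4}|g|_\cY\sup_{|I|\le2}|Z^If|_W.
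\end{split}
\end{equation}

Expand $Z^I\cN=-Z^I(Uw)$ by the Leibniz rule. Let $m\le N/2$ be the smaller of the numbers of letters falling on the two unknown factors. The multinomial coefficient is at least $2^m$, and it enters \eqref{Gnorm} to the power $-\kappa$. Since $2^{-\kappa m}\lambda^m(m+1)^{C}\lesssim\lambda_\flat^m$, the factor with $m$ letters is controlled by $L$, even after five more letters are applied. Thus \eqref{B1} proves the $W$ part of \eqref{N1}. It also covers the piece $\chi_\ell\cN$, because $|\chi_\ell f|_{X_p}\lesssim|f|_W$.

{\bf Step 2.} For $\ell/2\le r\le R+2$, put $\vartheta=t\tilde v/q$ and $G=q^{-1}\Gamma\psi=\psi_y+\vartheta\Theta$. With $[f,g]=f_yg_\theta-f_\theta g_y$,
\[
r^4\{\psi,\Delta\psi\}=\p_y[\psi,\psi_y]+\p_\theta[\psi,\psi_\theta]+2\Theta(\psi_{yy}+\psi_{\theta\theta}).
\]
Substituting $\psi_y=G-\vartheta\Theta$, we obtain
\begin{equation}\label{null}
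\begin{split}
r^4\{\psi,\Delta\psi\}={}&\p_y\big(G\Theta_y-\Theta G_y+(\vartheta_y-\vartheta)\Theta^2\big)+\p_\theta\big(G\Theta_\theta-\Theta G_\theta\big)\\
&+2\Theta(G_y+\Theta_\theta)-\vartheta_y\Theta^2.
\end{split}
\end{equation}
The ratio $\vartheta_y/\vartheta$ is admissible, and $\vartheta\Theta^2=\Theta(G_{\ne}-\p_y\psi_{\ne})$. Hence $(1-\chi_\ell)\cN$ is a sum of terms $t\cP_1(g\,\cP_2g')$. Here $\cP_1,\cP_2$ are admissible of order at most one and of degrees $-4$ and $0$, supported in $\ell/4\le r\le R+2$. The functions $g,g'$ are components of $\mathbf g$, and one of them is $\Theta$.

On such annuli we have
\begin{equation}\label{B2}
|g\,\cP_2g'|_{-1,\alpha+\alpha'}+|g'\,\cP_2g|_{-1,\alpha+\alpha'}\lesssim|\cP_2|\,\big(|g|_{0,\alpha}+|\p_\theta g|_{0,\alpha}\big)|g'|_{1,\alpha'}.
\end{equation}
To prove this, localize to a unit interval in $y$ and pair with an $H^1$ test function. Integrate by parts if the derivative falls on $g$. Then put $g$ in $L^2_yL^\infty_\theta$ and use $H^1\subset L^\infty_yL^2_\theta$.

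Take $\alpha=1/4$ and $\alpha'=a+2-p$. Then $\alpha+\alpha'-4\ge a-2p$, and $t\le\ell^{-2}$. So for either order of the factors, the norm $\ell^{-2p}|\cdot|_{-2,a-2p}$ of our term is at most a constant times
\begin{equation}\label{B3}
\ell^{2-p}\,\big(|g|_{\cY_2}+|\p_\theta g|_{\cY_2}\big)\cdot\ell^{-p}|g'|_{1,a+2-p}.
\end{equation}
For $p=7/4$ we expand as in Step 1, and let $g$ be the factor with fewer letters. This proves \eqref{N1}. Lemma \ref{mix} then gives \eqref{N2}.
\end{proof}

\subsection{The low norm}
Assume that the background is chosen so that
\begin{equation}\label{avg}
\int\eta'(t)\,w_\circ(t)\,dt=0.
\end{equation}
We have $t\p_tw_\circ=\cN_\circ$, and $t\p_t$ commutes with $\cZ$. Also $\int Z^I(t\eta'w_\circ)\,dt/t=0$ for every $I$. By \eqref{Leib}, the averages $\int\eta'Z^Iw_\circ\,dt$ therefore contribute only $O(\lambda)$ times the norm of $w_\circ$. Integrating in time,
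\begin{equation}\label{zero}
\|w_\circ\|_{\lambda,N;X_p}\lesssim\delta^{-1}\|\cN\|_{\lambda,N;X_p}.
\end{equation}

\begin{lemma}\label{lowlem}
Assume \eqref{avg}, $\lambda\ge2^{-\kappa/4}\lambda_0$ and $\|w\|_{\lambda,N-5;X}+\|\cN\|_{\lambda,N-5;X}\le M$. Let $Q=\max\{M,(T\ell^2)^{-1}\}$. Then $L\le\ell^{-1/32}Q^CM$.
\end{lemma}

\begin{proof}
Note that $Q\ge\delta^{-4}$. We lower the radius from $\lambda$ to $\lambda_\flat$ in a fixed number of steps. Each step allows a few more fields at the cost of a constant, and we omit radii and orders from the notation.

Lemma \ref{mix} gives $\|\mathbf g\|_\cY+\|\mathbf w\|_W\lesssim M$. We have
\begin{equation}\label{ident}
t\tilde v\,\p_\theta\psi=(\Gamma\psi)_{\ne}-E\psi_{\ne}.
\end{equation}
Let $z=\ell^{-4}\|\psi_{\ne}\|_{H^{0,1/4}}$. By \eqref{ident} and \eqref{Sob},
\[
z\lesssim Q\ell^{-2}\big(\|\Gamma\psi\|_{H^{0,a}}+\|\psi_{\ne}\|_{H^{1,a}}\big)\lesssim Q\big(M+(zM)^{1/2}\big).
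\]
Hence $\psi_{\ne}$, $\Theta$ and their $\cZ$ derivatives are $O(Q^2M)$ in $\cY_2$, and $w_{\ne}$ is $O(Q^2M)$ in $X_2$.

Suppose that $\|\mathbf g\|_{\cY_2}\le\Lambda M$ with $\Lambda\ge1$. Then $\ell^{-2}\|\mathbf g\|_{H^{1,a}}\lesssim\Lambda^{1/2}M$ by \eqref{Sob}. Use \eqref{B3} with $p=2$, always with $g$ coming from the factor $\Theta$. This gives $\|\cN\|_{X_2}\le Q^C\Lambda^{1/2}M$. By \eqref{zero}, the same bound holds for $\|w\|_{X_2}$. Lemma \ref{mix} with $p=2$ then replaces $\Lambda$ by $Q^C\Lambda^{1/2}$.

Initially we may take $\Lambda\approx\ell^{-1/2}$, since $|\cdot|_{\cY_2}\lesssim\ell^{-1/2}|\cdot|_\cY$. Four iterations prove the lemma.
\end{proof}

\subsection{Very high derivatives}
The bounds \eqref{L2} and \eqref{N2} together lose a factor $n^{4\kappa}$ on words of length $n$. For very large $n$ we use a cruder estimate with no such loss.

\begin{lemma}\label{high}
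If $L\le\ell^{-1/8}$, then
\[
[w]_{2,N;W}\lesssim\delta^{-2}[w]^{\rm in}_{2,N;W}+\ell^{-8}[w]_{1,N;W},
\]
where $[\,\cdot\,]^{\rm in}$ is the norm over $[T/2,T]$.
\end{lemma}

\begin{proof}
Let $\mathcal T=tD+U$, so that $\mathcal Tw=t\beta\Theta$. By \eqref{U} and \eqref{B1}, $|Uf|\lesssim\ell^{1/8}(|\Gamma f|+\sup_Z|Zf|)$ on $B_{R+1}$. With \eqref{Gamma} this implies
\begin{equation}\label{Gf}
|\Gamma f|\lesssim|\mathcal Tf|+\sup_{Z\in\cZ}|Zf|.
\end{equation}
The field $U$ is divergence free and $|U\log\rho|\lesssim\ell^{1/8}$. Hence $t\p_t|f|_W\le|\mathcal Tf|_W+C\ell^{1/8}|f|_W$ for $f$ supported in $B_{R+1}$.

Let $\mathcal E$ be the expression $[w]_{1,N;W}$ with $Z^Iw$ replaced by $\mathcal TZ^Iw$. Apply the last inequality to $\eta Z^Iw$ with the weight $\mu_n$. Since $\ell^{1/8}\ll\delta^2$, we get
\begin{equation}\label{H1}
[w]_{2,N;W}\lesssim\delta^{-2}\big([w]^{\rm in}_{2,N;W}+\mathcal E\big).
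\end{equation}
By \eqref{Leib},
\[
\mathcal TZ^Iw=Z^I(t\beta\Theta)-\sum_{J\ne\emptyset}\ad^J(tD+U)\,Z^{I\setminus J}w.
\]
By \eqref{e3} and $|w|_X\lesssim\ell^{-7/2}|w|_W$, we have $[t\rho\nabla\psi]_{1,N;H^{0,5/2}}\lesssim\ell^{-4}[w]_{1,N;W}$. This bounds the first term. The commutators with $tD$ contribute $O(\delta^4)[w]_{2,N;W}$, as before.

Let $|I|=n$ and $1\le|J|\le n/2$. By Lemma \ref{calc}(iii), Lemma \ref{frames}(ii) and \eqref{B1}, $\ad^JU$ is a combination of $\Gamma,\p_\theta,Y,Y_1,Y_2$ with coefficients $c_J$ satisfying
\[
\sum_{m\le N/2}(m+1)^42^{-\kappa m}\frac{\lambda_0^m}{m!^\sigma}\sup_{|J|=m}\|c_J\|_{L^\infty(\mathcal J\times B_{R+1})}\lesssim\ell^{1/8}.
\]
By \eqref{Gf} and the improved form of \eqref{comb}, these terms contribute $O(\ell^{1/8})([w]_{2,N;W}+\mathcal E)$.

For $|J|>n/2$, write $\ad^JU$ in the frame $\rho\p_i$. By Lemma \ref{frames}(ii), its coefficients are controlled in $H^{0,0}$ by $[t\rho^{-1}\nabla\psi]_{1,N;H^{0,0}}\lesssim\ell^{-4}[w]_{1,N;W}$. For the other factor use
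\[
\sup\rho^{1-a}|\nabla f|\lesssim\ell^{-3}\sup_{|I'|\le3}|Z^{I'}f|_W,
\]
which follows from Lemma \ref{calc}(iii) and \eqref{Sob}. This factor has fewer letters, so these terms contribute $O(\ell^{-7}L)[w]_{1,N;W}$.

Altogether $\mathcal E\lesssim\delta^4[w]_{2,N;W}+\ell^{-57/8}[w]_{1,N;W}$. Insert this in \eqref{H1}.
\end{proof}

\section{Proof of the main theorem}\label{main}

\subsection{The induction}
Let $C_0$ be a large absolute constant. Choose $b$ small in terms of $C_0$, then $\ell_1$ small, and finally $\epsilon_0$ small. Set $\ell_0=1$, $\ell_{j+1}=\ell_j^{1+b}$ for $j\ge1$, and
\[
\delta_j=\ell_j^{b^2},\qquad T_j=\delta_j^4\ell_j^{-2},\qquad\lambda_{j+1}=(1-C_0\delta_{j+1})\lambda_j,\qquad M_{j+1}=\delta_{j+1}^{-C_0}M_j.
\]
Here $M_0$ is a large multiple of $\epsilon$. Then $T_0=1$ and $\lambda_j\ge2^{-\kappa/4}\lambda_0$ for all $j$. Put $\epsilon_1=\ell_1^{-1/b}M_0$, and require $\epsilon_1\le\ell_1^{2/b}$.

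We construct backgrounds $\omega_j$ with the following properties. The perturbation $w$ and the norms are those associated with $(\omega_j,\ell_j)$, over the interval $[T_j/2,T_j]$:
\begin{equation}\label{Hj}
\begin{gathered}
\mathfrak b(\omega_j,\ell_j,\lambda_j)\le\epsilon_1^{1/2}\sum_{i\le j}\ell_i^{1/20},\\
\|w\|_{\lambda_j;X}+\|\cN\|_{\lambda_j;X}\le M_j,\qquad\|w_\circ\|_{\lambda_j;X}\le\epsilon_1\ell_j^{1/10}.
\end{gathered}
\end{equation}
In addition, $\omega_j$ and $\omega(t)$, $t\le T_j$, are supported in the ball of radius $R+\sum_{1\le i\le j}\ell_i^{1/2}\le R+1/4$.

For $j=0$, take the multiple $\omega_0$ of $\omega_*$ with $\int\omega_0=\int\omega_{\rm in}$. Then \eqref{Hj} follows from Lemma \ref{local} and Lemma \ref{frames}(i), if $\lambda_0$ is small.

Assume \eqref{Hj} for some $j$. We write
\[
d=\ell_j,\quad\ell=\ell_{j+1},\quad\delta=\delta_{j+1},\quad T=T_j,\quad T'=T_{j+1},\quad K=d/\ell.
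\]
Then $K\ge\delta^{-4}$, $(T\ell^2)^{-1}\le K^3$, $2T\le T'$ and $M_j\le K^{2C_0}M_0$. For each of the finitely many absolute exponents $C$ below,
\begin{equation}\label{small}
K^CM_j\le\epsilon_1\ell^{-1/100},\qquad K^C\epsilon_1\le\epsilon_1^{1/2}\ell^{-1/100}.
\end{equation}
For $j\ge1$ this holds because $K\le\ell^{-b}$, and for $j=0$ by the choice of $\epsilon_1$. We write $M^\sharp$ for any quantity $K^CM_j$, and $\xi$ for any quantity $K^C\epsilon_1\ell^{1/10}$. Thus $\xi\le\epsilon_1^{1/2}\ell^{1/20}\le\delta^2$.

\subsection{Changing the background}
Let $\bar w=\int\eta'w_\circ\,dt$ and $\omega_{j+1}=\omega_j+\bar w$. This is an average of the solution, so it has the right support and integral. The new perturbation satisfies \eqref{avg}. We denote by $\bar\psi,\bar\Omega,\bar V,\bar\beta$ the quantities associated with $\bar w$.

\begin{lemma}\label{change}
We have $|\bar w|+|\bar\Omega|\le\xi d^{9/4}$. With respect to $\cZ(\omega_{j+1},\ell)$, at radius $(1-C\delta)\lambda_j$ and on $[T/2,T]$, the following hold.

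(i) The quantity $\mathfrak b$, even with the weights $\rho_d$ in place of $\rho$, is at most $\mathfrak b(\omega_j,d,\lambda_j)+\xi$.

(ii) The new perturbation satisfies $\|w\|_X+\|\cN\|_X\le M^\sharp$.

(iii) The function $F=t\eta'w_{\ne}$ satisfies \eqref{Fhyp} with $M=\delta^{-C}M_j$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We first change the scale and keep the background. The fields $S,\p_\theta$ do not change. Marking objects at scale $d$ with an index $d$, we have
\[
Y_e=K^{-1}\chi_\ell Y_e^d,\qquad Y=\sum_i\frac{x_i}{\tau d}Y_i^d+(1-\chi_d)\frac{\tau_d}\tau Y^d.
\]
The coefficients are $K^{-1}$ times symbols at scale $\ell$. By Lemma \ref{frames}(i), the $\cZ(\omega_j,\ell)$ norm at radius $(1-\delta)\lambda$ is at most the $\cZ(\omega_j,d)$ norm at radius $\lambda\le\lambda_j$. This holds over weighted $L^2$ and $L^\infty$ spaces, and over the space $X$ at scale $\ell$.

Here the bounds on symbols require \eqref{adm} for the new fields, so we argue by induction on the order. The bound \eqref{adm} up to order $N$ controls symbols up to order $N$. This gives the comparison, and hence \eqref{adm}, up to order $N+1$.

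{\bf Step 2.} We estimate the increment. Since $Z^I\bar w=\int Z^I(t\eta'w_\circ)dt/t$, the old $X$ norm of $\bar w$ is bounded by that of $w_\circ$. By \eqref{e3}, $\rho_d\nabla\bar\psi$ is $O(\xi d^{7/2})$ in $H^{-1,3/4}$ at scale $d$. It is supported in $B_{R+1}$.

On functions independent of time, $S=-E$. On $B_{R+2}$, each $\rho_d\p_i$ is an admissible combination of $E,\p_\theta,Y_1^d,Y_2^d$. So each $\rho_d\nabla$ derivative of such a function costs one field. We reduce the radius, and use the Sobolev inequality and Step 1. This gives, in the Gevrey norm of $\cZ(\omega_j,\ell)$,
\begin{equation}\label{incr}
\|\nabla^m\bar\psi\|_{\rho_d^{3/4-m}L^\infty}\le\xi d^{7/2},\qquad1\le m\le31.
\end{equation}
The pointwise bounds on $\bar w$ and $\bar\Omega=r^{-1}\p_r\bar\psi$ follow. We claim that in the same norm
\begin{equation}\label{incrV}
\sum_{|\nu|\le30}\|\p^\nu\bar V\|_{\tau_d^{-1}\rho_d^{-|\nu|}L^\infty}\le\xi.
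\end{equation}
Fix a small constant $c>0$. For $r\ge cd$, the claim follows from \eqref{incr} and $\bar V=(\bar\Omega-\bar\Omega(0))/r^2$.

On $B_{d/2}$ we have $Y_i^d=d\p_i$. So \eqref{Hj}, the Sobolev inequality and \eqref{Vform} give $|(d\p)^\nu\bar V|\le\xi(4/\lambda_0)^{|\nu|}|\nu|!^\sigma$ there, for all $\nu$. On $B_{cd}$, the fields $E,\p_\theta,Y,Y_e$ at scale $\ell$ are combinations of $d\p_i$ whose coefficients have Gevrey norm $O(c+K^{-1})\le1/8$. Lemma \ref{frames}(i) gives \eqref{incrV} on this ball.

{\bf Step 3.} We now change the background. The new frame differs from the old one by the angle $t\bar\Omega(0)=O(\xi)$. The fields $\p_\theta$ and $Y$ do not change, the $Y_e$ are rotated by this angle, and
\[
E^{\rm new}=E+(q^{\rm new}-q)\tau Y,\qquad S^{\rm new}=S+t\bar\Omega(0)\p_\theta-(q^{\rm new}-q)\tau Y.
\]
By \eqref{incrV} and $\tau\le K^2\tau_d$, the coefficient $(q^{\rm new}-q)\tau$ is $\xi$ times an admissible function. By the second form of Lemma \ref{frames}(i), passing to the new fields costs a factor $1-\delta$ in the radius and nothing in the norm. The same is true for the spatial fields alone, which are the only ones that enter $\mathfrak b$. With \eqref{incrV} this proves (i).

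The norms $X$ at the two scales differ by at most $K^C$. The new perturbation is $w-\bar w$, and the new nonlinearity is $\cN+t\bar\Omega\p_\theta w-t\bar\beta\p_\theta\psi$. By \eqref{incrV}, $t\bar\Omega$ and $t\rho^2\bar\beta$ are admissible. This proves (ii).

The function $w_{\ne}$ is unchanged. With the old fields, \eqref{Fhyp} follows from \eqref{Hj} by reducing the radius, since $d\p_i=Y_i^d$ on $B_{d/2}$. Steps 1 and 3 transfer it to the new fields over the same spaces, so no power of $K$ appears. This proves (iii).
\end{proof}

\subsection{Propagation to the next time}
From now on everything refers to $(\omega_{j+1},\ell)$. Let $N_0=\lceil\ell^{-12}\rceil$, and fix $N\ge N_0+4$. Suppose that on $\mathcal J=[T/2,t_*]$
\begin{equation}\label{boot}
L\le\epsilon_1\ell^{-1/8},\qquad{\rm supp}\,\omega(t)\subseteq B_{R+1/2}.
\end{equation}
By Lemma \ref{change}(ii), Lemma \ref{lowlem} and \eqref{small}, this holds with room to spare for $t_*=T$. We improve it for every $t_*\le T'$.

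{\bf Step 1.} After reducing the radius, all norms of $w$ over $[T/2,T]$ are at most $M^\sharp$. We have
\begin{equation}\label{Duh}
\eta w=P^{-1}(t\eta'w)+P^{-1}(\eta\cN).
\end{equation}
Apply Proposition \ref{lin2} at order $N_0$, with $s=1$ for the first term and $s=0$ for the second. With \eqref{N2} we get
\[
[w]_{1,N_0;X}\le M^\sharp+C\delta^{-8}N_0^{4\kappa}\ell^{1/8}[w]_{1,N_0+4;X}\le M^\sharp+\ell^{1/50}[w]_{1,N;X}.
\]
Here we used $48\kappa\le0.096$, which is the reason for the restriction on $\sigma$. By Lemma \ref{high}, the words of length greater than $N_0$ contribute to $[w]_{1,N;X}$ at most
\[
C\ell^{-7/2}N_0^{-1}[w]_{2,N;W}\le M^\sharp+C\ell^{1/2}[w]_{1,N;X}.
\]
Hence $[w]_{1,N;X}\le M^\sharp$.

{\bf Step 2.} By \eqref{N2}, $[\cN]_{-\kappa,N-1;X}\le M^\sharp$. Then \eqref{Duh} and \eqref{L2} give $[w]^\infty_{-\kappa,N-4;X}\le M^\sharp$. Reducing the radius and using \eqref{N2} again, we obtain at some radius $\lambda=(1-C\delta)\lambda_j$
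\begin{equation}\label{out}
\|w\|_{\lambda,N-5;X}\le M^\sharp,\qquad\|\cN\|_{\lambda,N-5;X}\le\epsilon_1\ell^{1/8}M^\sharp.
\end{equation}
Lemma \ref{lowlem} and \eqref{small} give $L\le\ell^{-1/32}M^\sharp\le\epsilon_1\ell^{-1/20}$.

By \eqref{Sob}, the radial velocity for $R\le r\le R+1$ is $O(\ell^3L)$. As $T'\le\ell^{-2}$, the radius of the support grows by less than $\ell^{1/2}$.

Both parts of \eqref{boot} are thus improved. Since $L$ is a finite sum, it is continuous in $t_*$. So \eqref{boot} and \eqref{out} hold with $t_*=T'$, and we let $N\to\infty$.

{\bf Step 3.} On $[T'/2,T']$ we write
\[
w=w_\circ+P^{-1}(t\eta'w_{\ne})+P^{-1}(\eta\cN_{\ne}).
\]
By Lemma \ref{change} and Proposition \ref{lin3}, the middle term is at most $\delta^{-C}M_j$ in $X$. By \eqref{zero}, \eqref{L2} and \eqref{out}, the other two terms and $\cN$ are at most $\epsilon_1\ell^{1/8}M^\sharp$. By \eqref{small}, this is at most $\min\{M_j,\epsilon_1\ell^{1/10}\}$.

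The exponent in $\delta^{-C}M_j$ and the number of reductions of the radius do not depend on $C_0$. Choosing $C_0$ larger than both proves \eqref{Hj} for $j+1$.

\subsection{Decay, scattering and depletion}
\begin{proof}[Proof of Theorem \ref{thm}]
Constants may now depend on $\ell_1$, so $\epsilon_1\lesssim\epsilon$, and the numbers $\xi$ have sum $O(\epsilon)$. By Lemma \ref{change}, $\omega_j\to\omega_\infty$ and $\Omega_j\to\Omega_\infty$ uniformly, with $|\omega_\infty-\omega_*|\lesssim\epsilon$.

Let $t\in[T_j,T_{j+1}]$ and $\ell=\ell_{j+1}\le t^{-1/2}$. Then $|\Omega_\infty-\Omega_{j+1}|\lesssim\epsilon\ell^{9/4}$, and this difference is supported in $B_{R+1}$. By \eqref{boot} and \eqref{out},
\begin{equation}\label{fin1}
|\mathbf g|_{0,1/4}\lesssim\epsilon\ell^{4-1/8},\qquad|\mathbf w|_W\lesssim\epsilon\ell^{-1/8},\qquad|\cN|_W\lesssim\epsilon\ell^{1/10}.
\end{equation}
It follows from \eqref{eq} that
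\begin{equation}\label{fin2}
|tDw|_{0,2}\lesssim\ell^{-2-7/4}|\Theta|_{0,1/4}+|\cN|_W\lesssim\epsilon\ell^{1/10}.
\end{equation}
So $|w|_{0,2}=\|\rho^{-3}w\|_{L^2}$ grows by $O(\epsilon\ell^{1/10}|\log\ell|)$ on this interval.

At time $T_j$ the weight and the background change. We have $\rho^{-3}-\rho_d^{-3}\lesssim K^5d^{1/4}\rho_d^{-13/4}$. So by \eqref{Hj}, this norm increases by at most $K^C(d^{1/4}M_j+\epsilon_1d^{1/10})$. Summing over $j$,
\begin{equation}\label{fin3}
|w(t)|_{0,2}\lesssim\epsilon\qquad\text{for all }t\ge1.
\end{equation}
Since $\rho\le r+t^{-1/2}$, this is the first bound in \eqref{T3}.

By \eqref{fin1}, $|\psi_{\ne}|_{0,4}\lesssim\epsilon$ and $|\Gamma\psi|_{0,2}\lesssim\epsilon/t$. By \eqref{loc} and \eqref{fin3}, $|\psi_{\ne}|_{2,4}\lesssim\epsilon$. Now \eqref{ident} and \eqref{Sob} give
\[
t|\Theta|_{0,0}\lesssim\epsilon/t+|\psi_{\ne}|_{1,2}\lesssim\epsilon/t+\big(\epsilon|\Theta|_{0,0}\big)^{1/2}.
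\]
Hence $|\Theta|_{0,0}\lesssim\epsilon t^{-2}$ and $|\psi_{\ne}|_{1,2}\lesssim\epsilon t^{-1}$.

The radial velocity is $-\Theta/r$. On $\DD\setminus B_\ell$ its $L^2$ norm is at most $C|\Theta|_{0,0}$, and on $B_\ell$ it is at most $C\ell^4|\psi_{\ne}|_{2,4}$. Outside $\DD$, harmonicity gives $\|\nabla\psi\|_{L^2}\lesssim|\Theta|_{0,0}$. Finally, $\nabla\psi_\circ$ is supported in $B_{R+1}$, and $\|\nabla\psi_\circ\|_{L^2}\lesssim|\mathbf g|_{0,0}\lesssim\epsilon/t$. This proves \eqref{T1}.

In the fixed frame, \eqref{fin1} and \eqref{fin2} give
\[
\|(\p_t+\Omega_\infty\p_\theta)\omega\|_{L^2}\lesssim\epsilon t^{-1}\ell^{1/10}+\epsilon\ell^{9/4-1/8}\lesssim\epsilon t^{-1-1/20}.
\]
Integration in time proves \eqref{T2}. By \eqref{Hj}, the angular mean of $f_\infty$ is $\omega_\infty$. The second bound in \eqref{T3} follows from the first by Fatou's lemma. Times $t\le1$ are covered by Lemma \ref{local}.
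\end{proof}

\appendix
\section{Gevrey norms defined by vector fields}

\subsection{Changes of frame}
For power series, $F\ll G$ means that each coefficient of $F$ is at most the corresponding coefficient of $G$. For $F=\sum F_nz^n$ with $F_n\ge0$, put $\langle F\rangle=\sum F_n\lambda^nn!^{1-\sigma}$. Then $\langle FG\rangle\le\langle F\rangle\langle G\rangle$. Below, $|c|$ is the norm of multiplication by $c$ on the underlying space.

\begin{lemma}\label{frames}
(i) Let $\cZ,\cZ'$ be two families of vector fields, such that each $Z'\in\cZ'$ is a finite sum $\sum_ic_iZ_i$ with $Z_i\in\cZ$. Suppose that
\[
\sum_{n<N}\frac{\lambda^n}{n!^\sigma}\sup_{Z',\,|I|=n}\sum_i|Z'^Ic_i|\le\mathfrak c.
\]
Then $\|f\|^{\cZ'}_{\lambda,N;\cB}\le\|f\|^{\cZ}_{\mathfrak c\lambda,N;\cB}$. The conclusion also holds if the hypothesis is stated with words of $\cZ$ and the radius $\mathfrak c\lambda$.

(ii) Let $M_Z$, $Z\in\cZ$, be matrices, and let
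\[
\mathfrak m=\sum_n(n+2)^3\frac{\lambda^{n+1}}{n!^\sigma}\sup_{Z,\,|I|=n}|Z^IM_Z|.
\]
Replacing each $Z$ by $Z+M_Z$ increases any Gevrey norm by a factor at most $e^{\mathfrak m}$.
\end{lemma}

\begin{proof}
(i) Define
\[
F_k(z)=\sum_n\frac{z^n}{n!}\sup_{|I|=n,\,|J|=k}\|Z'^IZ^Jf\|,\qquad C(z)=\sum_{n<N}\frac{z^n}{n!}\sup_{Z',\,|I|=n}\sum_i|Z'^Ic_i|.
\]
Expanding the innermost letter of $I$ gives $F_k'\ll CF_{k+1}$ up to degree $N-1$. Hence, up to degree $N$,
\[
F_0\ll\sum_kF_k(0)\frac{(\int_0^zC)^k}{k!}\ll\sum_kF_k(0)\frac{z^kC^k}{k!}.
\]
Since $\langle z^kC^k\rangle\le k!^{1-\sigma}(\mathfrak c\lambda)^k$, the first statement follows. For the second, use induction on $N$. The first statement, applied to the family of coefficient vectors $(c_i)$, gives its own hypothesis at the next order.

(ii) Define $F_k$ in the same way from the expressions $Z^I(Z+M)^Jf$, and $C$ from the matrices $M_Z$. Then $F_{k+1}\ll F_k'+CF_k$. Therefore
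\[
\sum_kF_k(0)\frac{z^k}{k!}\ll e^{\int_0^zC}F_0.
\]
This holds for any underlying norm, including a time weight. Now use \eqref{mu}, and the fact that $\langle\cdot\rangle$ remains submultiplicative when the weight $(n+1)^3$ is inserted.
\end{proof}

\begin{proof}[Proof of Lemma \ref{calc}]
(i) Express $\cZ$ in the frame $t\p_t,\rho\p_1,\rho\p_2$. The coefficients are products of symbols with $1$ or $q=V/(2V+x\cdot\nabla V)$. Suppose that they have norm at most $\mathfrak c$ up to order $N-1$. If $\mathfrak c\lambda_0$ is small, Lemma \ref{frames}(i) bounds symbols up to order $N$, independently of $\mathfrak c$. In the same way it bounds $\rho^d$ in $\rho^dL^\infty$. By \eqref{adm}, the product rule and a Neumann series around $V=V_*$, the function $q$ is then bounded up to order $N$, again independently of $\mathfrak c$. So the induction closes for a fixed $\mathfrak c$. The other functions are treated like $q$.

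(ii) Form the vector of the coefficients of $\cP$ and their $\rho\nabla$ derivatives up to order two. The map $\ad_Z$ acts on this vector as $Z+M_Z$, with admissible $M_Z$. By Lemma \ref{frames}(ii), $\sum_n\lambda^nn!^{-\sigma}\sup_{|J|=n}|\ad^J\cP|\lesssim1$. The same holds with $\cP$ replaced by its commutators of length at most four. Shifting the index by four gives \eqref{adP}. A factor $t$ only adds the identity to $M_S$.

(iii) On $B_{R+2}$,
\[
\p_i=\ell^{-1}Y_i+(1-\chi_\ell)r^{-2}\big(x_i\tau Y+x_i^\perp\p_\theta\big).
\]
So $\tau^{-1}\rho\p_i\in\cM$, and $\cM$ contains every admissible vector field of degree zero supported in $\overline B_\ell$. This covers all commutators involving a field $Y_e$, and shows that $[Y_e,tD]\in t\ell^2\cM$. The remaining commutators follow from
\[
[S,tD]=0,\quad[S,\Gamma]=t\ell^2\p_\theta,\quad[Y,tD]=t\ell^2\frac{r\p_rv}{\rho^2}\p_\theta,\quad[Y,E]=\Big(r\p_rq+\frac{2qr^2}{\rho^2}\Big)Y.
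\]
Thus $\ad_Z$ again acts on coefficient vectors as $Z+M_Z$, and we conclude as in (ii).
\end{proof}

\subsection{The initial time interval}
\begin{lemma}\label{local}
Let $w=\omega-\omega_0$, where $\omega_0$ is the multiple of $\omega_*$ with $\int\omega_0=\int\omega_{\rm in}$. If $\epsilon$ is small, then for $t\in[0,1]$ and all $i,\nu$,
\[
\|\p_t^i\p^\nu w\|_{L^\infty}+\|\p_t^i\p^\nu\nabla\psi\|_{L^\infty}\le\epsilon\,C^{1+i+|\nu|}(i+|\nu|)!^\sigma.
\]
\end{lemma}

\begin{proof}
The velocity is bounded, so the support stays in a fixed ball. Hence every derivative of $\nabla\psi$ is bounded in $L^\infty$ by the same derivative of $w$. In the fixed frame,
\[
\p_tw+(u_0+\nabla^\perp\psi)\cdot\nabla w+\nabla^\perp\psi\cdot\nabla\omega_0=0,
\]
where $u_0$ is the velocity of $\omega_0$. Let $G=\sum_{n\le N}\mu^nn!^{-\sigma}\max_{|\nu|=n}\|\p^\nu w\|_{L^\infty}$, and let $G_1$ be the same sum with an extra factor $n$. For small $\mu(t)$, the transport estimate and \eqref{comb} give
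\[
\dot G\le(\dot\mu/\mu+C+CG/\mu)G_1+CG.
\]
Take $\mu=\mu(0)e^{-(C+1)t}$. Then $G\lesssim\epsilon$ on $[0,1]$, uniformly in $N$.

For time derivatives, set
\[
G^{(k)}=\sum_{i\le k}\sum_n\frac{\mu_1^i\mu^n}{(i+n)!^\sigma}\max_{|\nu|=n}\|\p_t^i\p^\nu w\|_{L^\infty}.
\]
The equation and the Leibniz rule give $G^{(k+1)}\le G^{(0)}+C(\mu_1/\mu)(1+G^{(k)})G^{(k)}$. If $\mu_1$ is small, then $G^{(k)}\le2G^{(0)}$ for all $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} A. P. Bassom and A. D. Gilbert, The spiral wind-up of vorticity in an inviscid planar vortex, J. Fluid Mech. 371 (1998).

\bibitem{BCV} J. Bedrossian, M. Coti Zelati and V. Vicol, Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations, Ann. PDE 5 (2019).

\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, Uniform inviscid damping and inviscid limit of the 2D Navier--Stokes equation with Navier boundary conditions, arXiv:2405.19249.

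\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, Publ. Math. IH\'ES 122 (2015).

\bibitem{BCJ} R. Beekie, S. Chen and H. Jia, Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows, arXiv:2610.08912.

\bibitem{BoMo} F. Bouchet and H. Morita, Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations, Physica D 239 (2010).

\bibitem{CL} K. Choi and D. Lim, Stability of radially symmetric, monotone vorticities of 2D Euler equations, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{DJ} J. Dahne and H. Jia, Dynamics of the linearized two-dimensional Euler equation around the symmetric dipole, arXiv:2611.35351.

\bibitem{DM} Y. Deng and N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, Comm. Pure Appl. Math. 76 (2023).

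\bibitem{GS} T. Gallay and V. \v Sver\'ak, Arnold's variational principle and its application to the stability of planar vortices, Anal. PDE 17 (2024).

\bibitem{GNRS} E. Grenier, T. Nguyen, F. Rousset and A. Soffer, Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method, J. Funct. Anal. 278 (2020).

\bibitem{HIZ} S. He, S. Iyer and W. Zhao, Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary, arXiv:2610.29975.

\bibitem{IJp} A. D. Ionescu and H. Jia, Axi-symmetrization near point vortex solutions for the 2D Euler equation, Comm. Pure Appl. Math. 75 (2022).

\bibitem{IJv} A. D. Ionescu and H. Jia, Linear vortex symmetrization: the spectral density function, Arch. Ration. Mech. Anal. 246 (2022); arXiv:2109.12815.

\bibitem{IJa} A. D. Ionescu and H. Jia, Nonlinear inviscid damping near monotonic shear flows, Acta Math. 230 (2023).

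\bibitem{Jia} H. Jia, Linear inviscid damping in Gevrey spaces, Arch. Ration. Mech. Anal. 235 (2020); arXiv:1904.01188.

\bibitem{JiaR} H. Jia, Remarks on the rate of linear vortex symmetrization, arXiv:2403.09397.

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).

\bibitem{MZ} N. Masmoudi and W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel, Ann. of Math. 199 (2024).

\bibitem{MMZ} M. V. Melander, J. C. McWilliams and N. J. Zabusky, Axisymmetrization and vorticity-gradient intensification of an isolated two-dimensional vortex through filamentation, J. Fluid Mech. 178 (1987).

\bibitem{Sch} D. A. Schecter, D. H. E. Dubin, A. C. Cass, C. F. Driscoll, I. M. Lansky and T. M. O'Neil, Inviscid damping of asymmetries on a two-dimensional vortex, Phys. Fluids 12 (2000).

\bibitem{WZZ} D. Wei, Z. Zhang and H. Zhu, Linear inviscid damping for the $\beta$-plane equation, Comm. Math. Phys. 375 (2020).

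\end{thebibliography}

\end{document}
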